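\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
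\title[Zeros of $p$-adic forms]{Zeros of $p$-adic forms in singly exponentially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $r$ forms of degree at most $d$ over $\Q_p$ in more than $(2r)^{d^C}$ variables have a nontrivial common zero, where $C$ is an absolute constant. The published bounds valid for all $p$ are doubly exponential in $d$, and it is known that $\exp(d^{1-o(1)})$ variables may be needed. The proof relates rank to smoothness for towers of equations over $\Z_p$, with no restriction on $p$.
\end{abstract}
\maketitle

\section{Introduction}

Kazhdan and Ziegler \cite{KZ} showed that a $p$-adic polynomial is equidistributed if its multilinear form has high rank modulo $p$, and drew geometric consequences from this. An arbitrary system of $p$-adic forms satisfies no such hypothesis. In this paper we replace an arbitrary system by a tower of equations of high rank, whose size is singly exponential in the degree. We then show that such towers have smooth $p$-adic points, also when $p$ is smaller than the degree.

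\subsection{Basic definitions}
For a field $K$, let $v_{d,r}(K)$ be the least integer such that any $r$ forms over $K$ of positive degrees at most $d$, in more than $v_{d,r}(K)$ variables, have a nontrivial common zero. Put $v_d=v_{d,1}$.

The \emph{bias} of a multilinear form $T$ over $\Z/p^\varphi$ is the average of $\exp(2\pi iT/p^\varphi)$. It equals the probability that the linear form obtained by fixing all arguments but one is zero. The \emph{partition rank} of $T$ is the least number of terms in an expression $T=\sum gh$, where $g,h$ are multilinear in complementary nonempty sets of arguments.

\subsection{The basic question}
Artin conjectured that $v_d(\Q_p)=d^2$. This holds when $p$ is large in terms of $d$ \cite{AxK}, but not in general \cite{T}. In fact, for every $p$ there are infinitely many $d$ with
\begin{equation}\label{lower}
v_d(\Q_p)\ge\exp(d^{1-o(1)})
\end{equation}
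(see \cite{AK,Bw,LM}). Brauer \cite{Br} proved that $v_{d,r}(\Q_p)$ is finite. Following work of Leep and Schmidt \cite{LS,S}, Wooley \cite{W} showed that more than $(rd^2)^{2^{d-1}}$ variables suffice for $r$ forms of degree $d$. For one form this is $d^{2^d}$.

\begin{question}
Is the growth of $v_d(\Q_p)$ singly or doubly exponential in $d$?
\end{question}

Better bounds are known in small degree \cite{HB,Di,DW}. Bik, Draisma and Snowden \cite{BDS} proved that the Zariski closure of the set of $p$-adic zeros has bounded codimension, and effective results in this direction appear in \cite{La,LSZ}. To our knowledge, every published bound valid for all $p$ is at least doubly exponential in $d$.

\subsection{Main results}

\begin{theorem}\label{main}
There is an absolute constant $C\in\mathbb N$ with the following property. Let $p$ be any prime, let $d\ge2$, and let $f_1,\dots,f_r\in\Q_p[x_1,\dots,x_n]$ be forms of positive degrees at most $d$. If $n>R:=(2r)^{d^C}$, then the projection of $\{x\in\Z_p^n:f_1(x)=\dots=f_r(x)=0\}$ to some $n-R$ of the coordinates has nonempty interior. In particular
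\[
v_{d,r}(\Q_p)\le(2r)^{d^C}.
\]
\end{theorem}

\begin{corollary}\label{growth}
For every prime $p$,
\[
1\le\limsup_{d\to\infty}\frac{\log\log v_d(\Q_p)}{\log d}\le C.
\]
If $[K:\Q_p]=m$, then $v_{d,r}(K)\le(2mr)^{d^C}$.
\end{corollary}

The theorem also removes the $p$-adic hypotheses from Birch's theorem \cite{Bi} in a singly exponential range.

\begin{corollary}\label{birch}
Let $f_1,\dots,f_r$ be forms of degree $d\ge2$ over $\Q$. Suppose that the locus where their Jacobian has rank less than $r$ has codimension greater than $(2r)^{d^C}$. If $d$ is odd, or more generally if there is a nonsingular real zero, then there is a nontrivial rational zero.
\end{corollary}

\begin{remark}
We have not optimized $C$. The proof does not decide whether the exponent in \eqref{lower} is the true one.
\end{remark}

\subsection{The method}
To solve $f\equiv0\pmod{p^k}$, we consider subrings of $\Q_p[x]$ containing $f/p^k$ and choose one of least cost. The number of its generators is bounded independently of $k$, and its equations have high rank relative to those of lower degree. A product has a factor of at most half its degree, so the equations fall into about $\log_2d$ levels. From one level to the next we can therefore afford to raise the number of equations to a fixed power, and to multiply the $p$-adic precision by a fixed constant. Most of the work goes into staying within these two limits.

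Several ideas come from earlier work. Minimal models are used for cubic systems in \cite{Di,DW}, and our subrings are iterated N\'eron dilatations. Regularization by rank appears in \cite{GT,AH}. Relative rank is due to Lampert and Ziegler \cite{LZ}, and Theorem \ref{tool} is a version of their bias--rank theorem with exponents independent of $d$. Reading a decomposition from a Taylor expansion at a point of the kernel is the method of Cohen--Moshkovitz \cite{CM} and Moshkovitz--Zhu \cite{MZ}. Chen and Ye \cite{CY} have proved the linear bias--rank relation conjectured in \cite{KZ}. Since we need explicit dependence on the order, we prove the weaker statement that we use. Cubes through a prescribed point are used in \cite{GT,KL}.

\subsection{Conventions}
Write $O=\Z_p$ and let $v$ be the valuation, so that $v(j!)<j$. We may assume that $d=2^L\ge4$. The \emph{level} of a degree $j$ is $\ell(j)=\lceil\log_2j\rceil$.

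Fix $\varpi\in\{2,p\}$. Sections \ref{s:tool} and \ref{s:models} are valid for both choices. We take $\varpi=2$ in Section \ref{s:large}, and $\varpi=p$ in Sections \ref{s:null} and \ref{s:smooth}. The notation $X\lesssim Y$ means $X\le\varpi^{d^{O(1)}}Y$ with an absolute implied constant. Put
\[
\rho_L=r\varpi^{d^{C_0}},\qquad \rho_{\ell-1}=\rho_\ell^{100}\quad(0\le\ell\le L).
\]
No implied constant will depend on $C_0$. We choose the integer $C_0$ last, so that every factor hidden in $\lesssim$ is at most $\rho_L^{1/100}$.

\section{The main tool}\label{s:tool}

\begin{definition}
A \emph{multilinear algebra} on $[m]$ over $\F_q$ is a commutative algebra $\Lambda=\bigoplus_{I\subset[m]}\Lambda_I$ with $\Lambda_\emptyset=\F_q$, in which $\Lambda_I\Lambda_{I'}$ lies in $\Lambda_{I\cup I'}$ if $I\cap I'=\emptyset$ and is zero otherwise. We write $\Lambda_+=\bigoplus_{I\ne\emptyset}\Lambda_I$.
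\end{definition}

The next lemma is a variant of the local rank argument of \cite{MZ}, phrased with the Jacobian extensions of \cite{Bo}.

\begin{lemma}\label{TB}
Let $\cF$ be a finite set of polynomials of degree at most $\Delta$ on $\F_q^n$, and suppose that $q\ge(4(m+1)\Delta(s+1)^{2m})^2$. Outside a subset of $\F_q^n$ of density at most $q^{-s/2}$, every common zero $x$ of $\cF$ has the following property. There are polynomials $g_1,\dots,g_s$ vanishing at $x$ such that
\[
f(\xi)\in(g_1(\xi),\dots,g_s(\xi))
\]
for all $f\in\cF$, all multilinear algebras $\Lambda$ on $[m]$, and all $\xi\in x+\Lambda_+^n$.
\end{lemma}

\begin{proof}
Put $\cF_0=\cF$. Let $r_k$ be the rank of the Jacobian of $\cF_k$ at $x$, and form $\cF_{k+1}$ by adding to $\cF_k$ all minors of size $r_k+1$ of this Jacobian. All these polynomials vanish at $x$.

Suppose that $r_m\le s$. Choose $g_1,\dots,g_{r_m}$ with independent differentials at $x$, the first $r_k$ of them lying in $\cF_k$ for each $k$. Extend them to formal coordinates $(g,y)$ centred at $x$. For $f\in\cF_k$, the derivative $\partial f/\partial y_i$ is a Jacobian minor of $(g_1,\dots,g_{r_k},f)$ in these coordinates. Hence $\partial/\partial y_i$ maps the ideal $(\cF_k)$ into $(\cF_{k+1})$, and the $y$-derivatives of $f\in\cF$ of order at most $m$ vanish at $x$. So each monomial of $f(0,y)$ has degree greater than $m$ or is divisible by some $y_i^p$. Such monomials vanish on $\Lambda_+$, and the property holds.

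Otherwise let $k\le m$ be least with $r_k>s$. There are at most $(m+1)(s+1)^m$ choices of $k,r_0,\dots,r_{k-1}$. They determine $\cF_k$, whose members have degree at most $\Delta'=\Delta(s+1)^m$. With probability at least $1/4$, a random set of $s+1$ linear combinations of $\cF_k$ has independent differentials at $x$. By B\'ezout's theorem, the common zeros of $s+1$ such polynomials at which the differentials are independent have density at most $(\Delta'/q)^{s+1}$. The exceptional density is thus at most $4(m+1)(s+1)^m(\Delta'/q)^{s+1}\le q^{-s/2}$.
\end{proof}

\begin{definition}
Attach a vector $x_I$ of $n_{|I|}$ variables to each set $I$ with $1\le|I|\le d$.
\begin{enumerate}
\item A \emph{form on $I$} is a linear combination of monomials, each consisting of one coordinate from each of $x_{I_1},\dots,x_{I_k}$ for some partition of $I$. A \emph{product} is a form $gh$, where $g,h$ are forms on complementary nonempty subsets.
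\item A \emph{multilinear system} consists of a list $E_{[j]}$ of $R_j$ forms on $[j]$ over $\F_p$ for each $j\le d$. Order-preserving bijections give a list $E_I$ on every ordered set $I$. Its level is $\ell(|I|)$.
\item The system has \emph{high rank} if, for every $j$, we have $R_j\le\rho_{\ell(j)}^2$, and no nontrivial $\F_p$-combination of $E_{[j]}$ is a sum of at most $\rho_{\ell(j)}^{10}$ products modulo the $E_I$ of lower level.
\end{enumerate}
\end{definition}

Let $q$ be the least power of $p$ with $q\ge\rho_0^{100d}$, and let $\chi$ be a nontrivial additive character of $\F_q$. Note that $[\F_q:\F_p]\le\rho_L$. Let $K$ be a simplicial complex with ordered vertices and faces of size at most $d$. Let $Z_K^\ell$ be the set of $\F_q$-points $(x_I)_{I\in K}$ that satisfy all the equations $E_I=0$, $I\in K$, of level at most $\ell$. Let $\mu_K^\ell$ give each point of $Z^\ell_K$ the mass $q^{\#\text{equations}-\#\text{variables}}$. We denote the total mass by $|\mu_K^\ell|$, and write $[j]$ also for the full simplex.

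\begin{theorem}\label{tool}
For a system of high rank and $0\le\ell\le L$, the following hold.
\begin{enumerate}
\item If $K$ has at most $4^{L-\ell}d^2$ vertices, then $\big||\mu_K^\ell|-1\big|\le q^{-\rho_\ell}$.
\item If $\ell(j)=\ell$ and $0\ne\lambda\in\F_q^{R_j}$, then $\big|\int\chi(\lambda E_{[j]})\,d\mu^{\ell-1}_{[j]}\big|\le q^{-\rho_\ell^4}$.
\end{enumerate}
Moreover, the equations $E_I=0$, $I\subset[d]$, have a solution over $\F_q$ with surjective Jacobian.
\end{theorem}

\begin{proof}
Statement (1) is trivial for $\ell=-1$. Assume it for $\ell-1$, omit the superscript $\ell-1$, and put $\rho=\rho_\ell$ and $\delta=q^{-\rho^{100}}$. We first record two consequences for the complexes used below.

(a) The equations whose largest vertex is $k$ are linear in the variables whose largest vertex is $k$. Let $r_k(x)$ be the dimension of the cokernel of this linear system. Call $x$ \emph{regular} if all $r_k(x)$ vanish. The Jacobian is surjective at a regular point. If $K_k$ is the complex induced on the first $k$ vertices, then $|\mu_{K_k}|=\int q^{r_k}d\mu_{K_{k-1}}$, so $\mu_{K_{k-1}}(r_k>0)\le2\delta$. With $m$ vertices, the regular points therefore have mass at least $1-2m\delta$, and the others have mass $\lesssim\delta$.

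(b) Let $I$ be a face, and let $h$ be the density of the image of $\mu_K$ with respect to $\mu_I$. Then $\int h^2d\mu_I$ is the mass of two copies of $K$ glued along $I$, so $\int(h-1)^2d\mu_I\le4\delta$. Hence the integrals against $\mu_K$ and $\mu_I$ of a function on $Z_I$ bounded by $1$ differ by at most $3\sqrt\delta$.

We shall replace a vertex by several copies, consecutive in the order, which have the same link and no edge between them. The general linear group acts on these copies and preserves $\mu$.

\smallskip
\emph{Proof of} (2). Put $T=\lambda E_{[j]}$. The fibres of $Z_{[j]}\to Z_{[j-1]}$ are vector spaces on which $T$ is linear. So the integral is $\beta=\mu_{[j]}(X)$, where $X$ is the union of the fibres on which $T$ vanishes. Suppose that $\beta>q^{-\rho^4}$, and put $s=\rho^6$.

Call $x\in X$ \emph{good} if $T(\xi)$ is a sum of $s$ products of two elements of $\Lambda_+$ whenever $\Lambda$ is a multilinear algebra on $[j]$ and $\xi$ is a $\Lambda$-valued solution of the equations of $Z_{[j]}$ reducing to the origin of the fibre of $x$. We claim that the points of $X$ which are not good have mass at most $3q^{-s/2}$.

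For each $k$, choose as many random directions, in the variables with largest vertex $k$, as there are equations with largest vertex $k$. For a given regular point, with probability at least $1/2$ all the resulting square matrices are invertible. On the locus where they are invertible, Cramer's rule identifies $Z_{[j]}$ with an open subset of an affine space, and $\mu_{[j]}$ with the uniform measure. In these coordinates $T$ is a unit times $\sum_aT_a(x')w_a$. Here $w$ is the fibre coordinate, and the $T_a$ are polynomials of degree at most $\rho_0^{4d}$. Lemma \ref{TB} applied to the $T_a$, averaging over the directions, and (a) prove the claim.

Form the \emph{box} $K$ by replacing each vertex $i<j$ of $[j]$ by $j+1$ copies. By $j-1$ applications of H\"older's inequality, the points of $Z_K$ whose restrictions to all maximal faces lie in $X$ have mass at least $(\beta/2)^{(j+1)^{j-1}}\ge q^{-\rho^5}$. For $\omega\in\{0,1\}^{j+1}$, combining the copies of each vertex with coefficients $\omega$ gives a point $x(\omega)\in Z_{[j]}$. Explicitly,
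\[
x(\omega)_I=\sum_{\alpha:I\setminus\{j\}\to[j+1]}\omega_\alpha\,x_{I,\alpha},\qquad\omega_\alpha=\prod_i\omega_{\alpha(i)}.
\]
For $\omega\ne0$, let $X_\omega$ be the event that $T(x(\omega))$ vanishes on the whole fibre of $Z_K\to Z_{K\setminus j}$. By multilinearity, the points just counted lie in every $X_\omega$. The mass of $X_\omega$ is $\int\chi(T(x(\omega)))\,d\mu_K$, and $X_\omega$ contains the event $x(\omega)\in X$. By (b), after a change of basis in the copies, both events have mass within $3\sqrt\delta$ of $\beta$. Using (a), (b) and the claim, we find a regular point of $Z_K$ for which every $x(\omega)$, $\omega\ne0$, lies in $X$ and is good. Setting to zero the variables that involve the vertex $j$ preserves these properties, and we do so. Now $x(0)=0$.

Consider functions $\xi_I(\omega)$ on $\{0,1\}^{j+1}$ of degree at most $|I|$, with $\xi(0)$ prescribed. Take the nonconstant coefficients of $\xi$ as unknowns. Take as equations the nonconstant coefficients of $E_I(\xi(\omega))$, for $E_I$ of level less than $\ell$. The Jacobian of this system is surjective at $\xi=x$. For $I\not\ni j$ this follows from the regularity of the box, because the $\omega_\alpha$ span the functions of degree at most $|I|$ vanishing at $0$. For $I\ni j$, vary only the variables involving $j$ and multiply the variation by some $\omega_i$. The products $\omega_i\omega_\alpha$ span the required functions.

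Let $\Lambda$ be the multilinear algebra generated by the $x_I$, $I\subset[j]$, modulo the equations of level less than $\ell$. Since $\Lambda_+$ is nilpotent, $x$ lifts to a solution $\xi$ over $\Lambda$ for which $\xi(0)$ is the tautological point. Every $\xi(\omega)$ then satisfies the equations of $Z_{[j]}$. As $T(\xi(\omega))$ has degree at most $j$ in $\omega$,
\[
T=T(\xi(0))=\sum_{\omega\ne0}(-1)^{|\omega|+1}T(\xi(\omega))\quad\text{in }\Lambda.
\]
Taking components in $\Lambda_{[j]}$ writes $T$ as a sum of at most $2^{2j+1}s$ products $gh$ over $\F_q$, modulo lower levels. Expand each $g$ in a basis of $\F_q/\F_p$, and apply a linear map $\F_q\to\F_p$ that does not kill $\lambda$. The result has at most $\rho^{10}$ products, contrary to high rank.

\smallskip
\emph{Proof of} (1). We have $|\mu_K^\ell|=\sum_\lambda\int\chi(\sum_I\lambda_IE_I)\,d\mu_K$, where $I$ runs over the faces of level $\ell$. The term $\lambda=0$ is within $\delta$ of $1$. For $\lambda\ne0$, take $I$ maximal with $\lambda_I\ne0$. Apply Cauchy--Schwarz once for each vertex of $I$, doubling that vertex and discarding the phases that do not involve it. What remains is $\lambda_IE_I$ evaluated at the differences of the copies. By (b) and (2), the term has modulus at most $2(q^{-\rho^4}+3\sqrt\delta)^{2^{-d}}\le q^{-\rho^3}$. There are at most $q^{\rho^3/2}$ terms, which proves (1).

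The last assertion follows from (1) for $\ell=L$, by the argument of (a).
\end{proof}

\section{Models}\label{s:models}

\subsection{Cost}
Let $S=O[z_a]$ be a polynomial ring in finitely many variables with weights in $[1,d]$. Degrees are weighted. The notation $t\cdot x$ means that each coordinate of $x$ of weight $j$ is multiplied by $t^j$.

Let $\hat S$ be the $O$-algebra generated by the $z_{a,I}$, for $I\subset[d]$ with $|I|=\deg z_a$, subject to $z_{a,I}z_{a',I'}=0$ when $I\cap I'\ne\emptyset$. It is graded by the subsets of $[d]$, and the symmetric group $\mathfrak S_d$ acts on it. On each component define $\diag:\hat S_I\to S$ by $z_{a,I}\mapsto z_a$. Define a ring homomorphism $\pol:S\to\hat S$ by $z_a\mapsto(\deg z_a)!\sum_Iz_{a,I}$. For $f\in\hat S_{[j]}$ and $F\in S_j$, one checks on monomials that
\begin{equation}\label{poldiag}
\pol(\diag f)_{[j]}=\sum_{\sigma\in\mathfrak S_j}\sigma f,\qquad\diag(\pol(F)_{[j]})=j!\,F.
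\end{equation}

\begin{definition}\leavevmode
\begin{enumerate}
\item A \emph{model} is a subalgebra $A\subset S[1/p]$ generated over $S$ by finitely many homogeneous elements with degrees in $[1,d]$. A \emph{multilinear model} is an $\mathfrak S_d$-stable subalgebra of $\hat S[1/p]$ generated over $\hat S$ by finitely many homogeneous elements with nonempty supports. For a multilinear model, $A_j$ means $A_{[j]}$.
\item $A^{<j}$ is the submodel generated by the elements of degree less than $j$. We put $Q_j(A)=A_j/(A^{<j})_j$. This is a finite $O$-module, and $R_j(A)$ denotes its least number of generators.
\item Put $D=2^{d^3}$, $\Gamma=2D(d!)^2$ and
\[
w_j=\Gamma^{2j}/\rho_{\ell(j)},\qquad w_j'=\Gamma^j/\rho_{\ell(j)}.
\]
We set $\cost A=\sum_jw_j\len Q_j(A)$, and define $\cost'A$ in the same way from $w'$. We use the convention $w_j=w'_j=0$ for $j<1$.
\item A \emph{step} of degree $j$ adjoins $g/p$ for some $g\in A$ of degree $j$, together with its $\mathfrak S_d$-orbit in the multilinear case. Its \emph{price} is $w_j$.
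\end{enumerate}
\end{definition}

A step of degree $j$ leaves $Q_i$ unchanged for $i<j$ and replaces it by a quotient for $i>j$. In degree $j$ it creates a cokernel of length at most $j!$. So if $A'$ is obtained from $A$ by steps of total price $\eta$, then
\begin{equation}\label{steps}
\cost A'\le\cost A+d!\,\eta-\sum_jw_j\len\ker\big(Q_j(A)\to Q_j(A')\big).
\end{equation}
The same holds with $w'$ in place of $w$. Conversely, any model $A'\supset A$ is reached by $\len\operatorname{coker}(Q_j(A)\to Q_j(A'))$ steps of degree $j$, for $j=1,2,\dots$ in turn. Steps can be pushed forward along graded homomorphisms.

Write $Q_j(A)=\bigoplus_b(O/p^{k_b})y_b$ with $y_b\in A_j$ and $k_b\ge1$. Then $p^{k_b}y_b$ is a polynomial $G_b$ over $O$ in the $z$'s and the $y$'s of lower degree. With a new variable $Y_b$ for each $y_b$, we call
\[
E_b=G_b(z,Y)-p^{k_b}Y_b
\]
the \emph{equations} of $A$. At a solution in a torsion-free $O$-algebra we have $Y_b=y_b(z)$, so every element of $A$ is integral there. In the multilinear case we transport the equations to all $I\subset[d]$ by order-preserving bijections. By construction,
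\begin{equation}\label{socle}
\lambda\not\equiv0\ (\mathrm{mod}\ p)\ \Longrightarrow\ p^{-1}\textstyle\sum_b\lambda_bG_b(z,y)\text{ lies in $A_j$ and is nonzero in }Q_j(A).
\end{equation}

\begin{lemma}\label{few}
Let $\cB$ be a multilinear model generated by the orbits of $n_j$ elements of degree $j$, for $j\le d$, and put $T=\sum w_jn_j$. Consider a class of multilinear models containing $\cB$ which is closed under passing to submodels containing $\cB$. Let $\cA$ have least cost in this class. Then $w_jR_j(\cA)\lesssim T$ for all $j$. If $\cB$ is generated in degrees at most $i$, so is $\cA$. The same holds for $w'$.
\end{lemma}

\begin{proof}
Discarding generators of degree greater than $i$ lowers the cost, which gives the second assertion. Fix $j$. Let $\cA^\circ$ be generated by $\cA^{<j}$, $p\cA_j$, $\cB$ and the $y_b$ of degree greater than $j$. Nothing changes below degree $j$, and
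\[
\len Q_j(\cA^\circ)\le\len Q_j(\cA)-R_j+j!\,n_j.
\]
For $m>j$, the module $Q_m(\cA^\circ)$ has at most $m!(R_m+n_m)$ generators. The kernel of its map to $Q_m(\cA)$ is killed by $p^m$, because a monomial of degree $m$ has at most $m$ factors of degree $j$. Minimality gives
\[
w_jR_j\le d\cdot d!\Big(T+\sum_{m>j}w_mR_m\Big),
\]
and we conclude by descending induction on $j$.
\end{proof}

Call a multilinear model \emph{$w$-minimal} if no multilinear model containing it has smaller cost. Define $w'$-minimal similarly.

Let $B$ be a model with $\sum w_jR_j(B)\le1$. Let $\cB$ be generated by the elements $\pol(y_b)_{[j]}/j!$, where the $y_b$ are the generators of $B$ and $j=\deg y_b$. Polarizing the steps that produce $B$, and then dividing by the factorials, shows that $\cost\cB\lesssim\cost B$. Let $\cA\supset\cB$ have least cost. It exists because the possible costs form a discrete set, and it is $w$-minimal. Let $A$ be the model generated by $\diag\cA$. Then $A_j=\diag\cA_j$ for $j\le d$, and $Q_j(A)$ is a quotient of $Q_j(\cA)$. By \eqref{poldiag} and Lemma \ref{few},
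\begin{equation}\label{hull}
B\subset A,\quad\pol A\subset\cA,\quad\cost A\lesssim\cost B,\quad R_j(A)\le R_j(\cA)\lesssim\rho_{\ell(j)}.
\end{equation}
If $B$ is generated in degrees at most $i$, so is $A$.

\begin{definition}
A model $A$ obtained in this way is \emph{robust}. We call it a \emph{robust hull} of $B$.
\end{definition}

\subsection{Types}
A \emph{type} is a commutative graded $O$-algebra $P$ with $P_0=O$, generated by $P_1$, such that $P_j$ is free of rank at most $D$ for $j\le d$. The largest of these ranks is the \emph{rank} of $P$. A \emph{$P$-point} assigns an element of $P_j$ to each variable of weight $j$. For the \emph{trivial type}, a polynomial ring in one variable, these are ordinary points.

Evaluating the elements of a model $A$ at the generic $P$-point and taking coordinates generates a model $A^P$. In the same way, with $z_{a,I}\in P_{|I|}$, a multilinear model $\cA$ gives $\cA^P$. These operations commute with $\pol$ and $\diag$. If $P,P'$ are types, we write $P\circ P'=\bigoplus_jP_j\otimes P_j'$.

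\begin{lemma}\label{types}
We have $Q_j(\cA^P)=Q_j(\cA)\otimes P_j^*$. If $\cA$ is $w$-minimal, then $\cA^P$ is $w'$-minimal.
\end{lemma}

\begin{proof}
There is a natural surjection $Q_j(\cA)\otimes P_j^*\to Q_j(\cA^P)$. For $\pi\in P_1^d$, the $P$-point $z_{a,I}\prod_{i\in I}\pi_i$ defines a graded homomorphism $\sigma_\pi:\cA^P\to\cA$. It sends $y\otimes\lambda$ to $\lambda(\pi_1\cdots\pi_j)y$. Some set of at most $D$ products $\pi_1\cdots\pi_j$ is a basis of $P_j$. So the surjection is an isomorphism, and the corresponding $\sigma_\pi$ are jointly injective on $Q_j(\cA^P)$.

Let $\cD\supset\cA^P$, and let $\gamma_j$ and $\alpha_j$ be the lengths of the kernel and cokernel of $Q_j(\cA^P)\to Q_j(\cD)$. Push forward by $\sigma_\pi$ the steps of degree less than $j$ that lead to $\cD$. Each becomes at most $d!$ steps over $\cA$, and together they kill the image of the kernel in $Q_j(\cA)$. By \eqref{steps} and $w$-minimality,
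\[
w_j\gamma_j\le D(d!)^2\sum_{k<j}w_k\alpha_k.
\]
Hence $\sum_jw'_j\gamma_j\le D(d!)^2\sum_kw_k'\alpha_k\sum_{j>k}\Gamma^{k-j}\le\sum_kw_k'\alpha_k$. That is, $\cost'\cD\ge\cost'\cA^P$.
\end{proof}

\begin{remark}\label{order}
Let $A$ be robust, and let $y=\sum_b\lambda_b(y_b)\in A_j^P$ with $\lambda_b\in P_j^*$. Suppose that $\sum y_b\otimes\lambda_b$ has order $p^o$ in $Q_j(A)\otimes P_j^*$. Then $\pol(y)_{[j]}$ has order at least $p^{o-v(j!)}$ in $Q_j(\cA^P)$, as one sees by applying $\diag\otimes1$ and \eqref{poldiag}.
\end{remark}

\subsection{Extensions through a point}
Minimality prevents a cheap homogeneous extension from making an equation highly divisible by $p$. We need the same for inhomogeneous extensions and for combinations of equations of different degrees. We homogenize with a variable $\tau$ of weight one.

Fix a robust model $A$, a type $P$ and $e=2^\ell\le d$. Let $A_{\rm low}$ be the submodel of $A^P$ generated in degrees at most $e/2$. For $e/2<j\le e$, let $E_j$ be the list of coordinates of the equations of $A$ of degree $j$ at the generic $P$-point. We regard them as elements of $A_{\rm low}[Y]$, where $Y$ denotes the variables attached to the generators of level $\ell$.

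\begin{proposition}\label{gauss}
Let $A'$ be obtained from $A_{\rm low}[\tau]$ by steps of degree at most $e/2$ and total price at most $\rho_\ell^{-2}$. Suppose that $A'$ has an $O$-point with $\tau=1$. If $\lambda=(\lambda_j)\not\equiv0\pmod p$, then
\[
\sum_{e/2<j\le e}\tau^{e-j}\lambda_jE_j\notin p^{4d^2}A'[Y].
\]
\end{proposition}

We begin with the multilinear part of the proof. Put $\cC=\cA^P$, and let $\cC_{\rm low}$ be its submodel generated in degrees at most $e/2$. Write $\pol\tau=\sum t_i$ and $t_I=\prod_{i\in I}t_i$. Let $\cB_0$ be generated by $\cC_{\rm low}[t]$ and the components of $\pol A'$.

\begin{lemma}\label{cohen}
Let $e/2<J\le e$. There are a discrete valuation ring with uniformizer $p$, and a point over it with all $t_i=1$, at which $\cB_0$ and $\cC^{<J}$ are integral. Suppose also that $g\in(\cC^{<J})_J$ and $g/p\in\cC\setminus\cC^{<J}$. Then we can arrange that $g=1$ at this point, and that its order-preserving copies $g_I$, $I\ne[J]$, vanish there.
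\end{lemma}

\begin{proof}
Let $u$ be the given point of $A'$, and write $h(u)$ for $(\diag h)(u)$. Call a multilinear model \emph{pointed} if $h(u)\in O$ for all its homogeneous elements $h$. The model $\cB_0$ is pointed. Let $\cB\supset\cB_0$ be a pointed model of least $\cost'$. By Lemma \ref{few}, it is generated in degrees at most $e/2$, and $R_j(\cB)\lesssim\rho_{\ell(j)}$.

Take the equations of $\cB$, the equations of $\cC$ with degrees in $(e/2,J)$, and $g$ if it is given. In the latter two, express the generators of $\cC_{\rm low}$ through the variables of $\cB$. We claim that setting $t=0$ and reducing modulo $p$ gives a system of high rank. Suppose instead that a nontrivial combination $\lambda E_{[j]}$ becomes a sum of at most $\rho_{\ell(j)}^{10}$ products $hh'$ modulo lower levels. Let $h$ be the factor with the smaller support, and denote that support by $I$.

First let $j\le e/2$. Evaluating at the generators of $\cB$ gives
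\[
\lambda G\equiv\sum\big(h-h(u)t_I\big)h'+\sum_{i\le j}t_ir_i\pmod{p\cB^{<j}}
\]
for some $r_i\in\cB_{[j]\setminus\{i\}}$. Adjoin the elements $(h-h(u)t_I)/p$ and $(r_i-r_i(u)t_{[j]\setminus\{i\}})/p$. This gives a pointed model $\cD$ in which $\lambda G\equiv ct_{[j]}\pmod{p\cD^{<j}}$ for some $c\in O$. Since $\lambda G\in p\cB$, evaluation at $u$ shows that $p\mid c$. So the nonzero class \eqref{socle} vanishes in $Q_j(\cD)$. But
\[
d!\big(\rho_{\ell(j)}^{10}w'_{\lfloor j/2\rfloor}+jw'_{j-1}\big)<w'_j,
\]
so \eqref{steps} contradicts the choice of $\cB$.

Now let $j>e/2$. The image of $\cB$ under $t=0$ contains $\cC_{\rm low}$, and its $\cost'$ is at most $\cost'\cC_{\rm low}+d!\rho_\ell^{-2}$. Adjoin to it the elements $h/p$ and the model $\cC$, obtaining $\cD$. For $i>e/2$, the module $Q_i(\cD)$ is a quotient of $Q_i(\cC)$. For $i=j$ the quotient is proper, since the class \eqref{socle}, or the class of $g/p$, has been killed. Therefore
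\[
\cost'\cD\le\cost'\cC+d!\big(\rho_\ell^{-2}+\rho_\ell^{10}w'_{e/2}\big)-w'_j<\cost'\cC,
\]
contrary to Lemma \ref{types}. This proves the claim.

By Theorem \ref{tool}, the system with $t=0$ has an $\F_q$-solution with surjective Jacobian. Deform it over $\F_q[[T]]$ to a solution with all $t_i=T$, replacing the equation $g=0$ on $[J]$ by $g=T^J$. Dividing each variable with support $I$ by $T^{|I|}$ gives a solution over $\F_q((T))$ with $t_i=1$, $g=1$ and surjective Jacobian. By Hensel's lemma it lifts to a Cohen ring of $\F_q((T))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
Suppose that the sum lies in $p^{4d^2}A'[Y]$. Choose $J$ minimizing $v(\lambda_j)-2dj$. Then $v(\lambda_J)\le2d^2$, and $v(\lambda_j)\ge v(\lambda_J)+2d$ for $j>J$. Write $\lambda_J=p^{v(\lambda_J)}(\nu_b)_b$ with $\nu_b\in P_J^*$. Substitute $y$ for $Y$ in degrees less than $J$, and $0$ for $Y$ in degrees greater than $J$. With $A''=A'\cdot(A^P)^{<J}$ and $F=\sum_bp^{k_b}\nu_b(y_b)\in(A^P)^{<J}$, we get
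\[
\tau^{e-J}\Big(F-\sum_bp^{k_b}\nu_b(Y_b)\Big)\in p^{2d}A''[Y].
\]
The components of $\pol A''$ are integral at the points of Lemma \ref{cohen}. Polarizing the coefficients of $Y$ and evaluating at such a point shows that $p^{2d}$ divides $(e-J)!\,p^{k_b}\nu_b$. Hence $p^d$ divides every $p^{k_b}\nu_b$.

Thus $F/p^d\in A^P$. Since some $\nu_b$ is primitive, the corresponding element of $Q_J(A)\otimes P_J^*$ has order $p^d$. By Remark \ref{order}, $\pol(F)_{[J]}=p^ag$ with $0\le a\le v(J!)$ and $g$ as in Lemma \ref{cohen}. At the point given by that lemma,
\[
\pol(\tau^{e-J}F)_{[e]}=(e-J)!\,p^a\sum_{I\subset[e],\,|I|=J}g_I\,t_{[e]\setminus I}
\]
has valuation at most $v(e!)<d$. This contradicts $\tau^{e-J}F\in p^{2d}A''$.
\end{proof}

\section{Large primes}\label{s:large}

In this section $\varpi=2$, so the $\rho_\ell$ do not depend on $p$.

\begin{proposition}\label{large}
If $p\ge\rho_0^{100d}$, then the equations of a robust model have a solution over $O$ with surjective Jacobian.
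\end{proposition}

\begin{proof}
For any type $P$, the polarizations of the equations for $P$-points form a system of high rank modulo $p$. Indeed, suppose that a nontrivial combination of degree $j$ is a short sum of products modulo lower levels. Evaluate at $Y_{b,I}=\pol(y_b)_I/|I|!$, and adjoin to $\cA^P$ the smaller factors divided by $p$. This kills the class of $\pol(\lambda G/p)_{[j]}$, which is nonzero by \eqref{socle} and Remark \ref{order} since $p>d$. Now \eqref{steps} contradicts Lemma \ref{types}. So Theorem \ref{tool} applies to this system, with $q=p$.

Let $\nu_P^\ell$ be the measure on the $P$-points modulo $p$ that satisfy the equations of level at most $\ell$, normalized as in Section \ref{s:tool}. We prove by induction on $\ell$ that
\[
\big||\nu_P^\ell|-1\big|\le p^{-\rho_\ell}\qquad\text{if $P$ has rank at most }2^{1+(d+1)(L-\ell)}.
\]
By Fourier expansion, it suffices to show that $|I_0|\le p^{-\rho_\ell^3}$, where $I_0=\int\chi(F)\,d\nu_P^{\ell-1}$ and $F$ is a nontrivial combination of the equations of level $\ell$. Let $J$ be the largest degree of an equation occurring in $F$.

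Let $C^k$ be the type whose $j$th component consists of the functions of degree at most $j$ on $\{0,1\}^k$. A $(P\circ C^k)$-point is a cube of $P$-points $x(\omega)$. Let $I_k$ be the integral of $\chi(\sum_\omega(-1)^{|\omega|}F(x(\omega)))$ against $\nu^{\ell-1}_{P\circ C^k}$. The \emph{top} of a cube consists of the coefficients of $\prod_{i\in I}\omega_i$ in the variables of weight $|I|$. Up to unit factors, it solves the polarized equations on $[k]$. A $(k+1)$-cube is the same as a pair of $k$-cubes with equal tops, and the normalizations agree. Hence, for a suitable function $g$,
\[
I_k=\int g\,d\mu_{[k]}^{\ell-1},\qquad I_{k+1}=\int|g|^2d\mu_{[k]}^{\ell-1}.
\]
So $|I_k|^2\le2I_{k+1}$ for $k<J$.

For $k=J$ the phase depends only on the top. Let $h$ be the density of the distribution of the top with respect to $\mu_{[J]}^{\ell-1}$. The integrals of $h$ and $h^2$ are the masses of the $J$-cubes and of the $(J+1)$-cubes, so $\int(h-1)^2\le4p^{-\rho_{\ell-1}}$. Theorem \ref{tool}(2) gives $I_J\le2p^{-\rho_\ell^4}$, and the bound for $I_0$ follows.

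Apply the result with $\ell=L$ to the trivial type $P$ and to $P'=O[t,\epsilon]/(\epsilon^2)$. A $P'$-solution is a solution together with a tangent vector, so $|\nu^L_{P'}|=\int p^{c(x)}d\nu_P^L$, where $c(x)$ is the dimension of the cokernel of the Jacobian. Both masses are close to $1$. Hence $c(x)=0$ for some $x$, and this $x$ lifts to $O$.
\end{proof}

\section{A Nullstellensatz modulo prime powers}\label{s:null}

When $p\le d$ the equations of a robust model need not be equidistributed modulo $p$, and the preceding argument fails. We work instead modulo powers $p^c$ with $c\le d^{O(1)}$. In this section and the next, $\varpi=p$, so that $p^c\lesssim1$.

The first lemma is a form of Warning's theorem (compare \cite{Sch}).

\begin{lemma}\label{warning}
The common zeros modulo $p^c$ of $s$ polynomials $\psi_i$ over $O$, of ordinary degree at most $\Delta$ and without constant terms, have density at least $2^{-s\Delta p^c}$.
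\end{lemma}

\begin{proof}
By Lucas' theorem, the indicator of the zero set is $\prod_i\binom{\psi_i-1}{p^c-1}$ modulo $p$. This nonzero function is killed by any $s\Delta p^c+1$ differences. A nonzero iterated difference of maximal order is constant. So every translate of some set of at most $2^{s\Delta p^c}$ points contains a zero.
\end{proof}

\begin{lemma}\label{prank}
Let $2\le k\le d+1$, $\varphi\le d^{O(1)}$ and $a\ge2$. A $k$-linear form over $\Z/p^\varphi$ with bias at least $p^{-a}$ has partition rank $\lesssim a^2$.
\end{lemma}

\begin{proof}
We use Lovett's inequality $\operatorname{bias}(T+T')\ge\operatorname{bias}(T)\operatorname{bias}(T')$ \cite{Lo}, whose proof works over $\Z/p^\varphi$. Indeed, the exponential average of a multiaffine form is at most the bias of its top part in modulus. This follows by summing over one argument, expanding the resulting condition in characters, and induction. Apply this to $x\mapsto T(x)+T'(x+y)$ and average over $y$.

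First let $\varphi=1$. Over $\F_q$, with $q=p^N$, the trace of $T$ is a sum of $N^k$ forms of bias at least $p^{-a}$. So the zero set of the polynomials $T(x_1,\dots,x_{k-1},\cdot)$ has density at least $q^{-aN^k}$. Lemma \ref{TB} applies with $m=k$, $s=\lceil3aN^k\rceil$ and some $N=O(k^3\log a)$, and gives a nonexceptional zero $x$. Let $v_1,\dots,v_k$ be the tautological vectors in the free multilinear algebra. Then $T(x_1+v_1,\dots,x_{k-1}+v_{k-1},v_k)$ is a sum of $s$ products of two elements of $\Lambda_+$, and its top component is $T$. Descending to $\F_p$ as in Theorem \ref{tool}, we obtain partition rank at most $2^ksN\le a(d\log a)^{O(d)}$.

In general, reduction modulo $p$ does not decrease the bias. So $T=T_1+pT'$, where $T_1$ is a sum of $s_1\le a(d\log a)^{O(d)}$ products. A product has bias at least $p^{-\varphi}$, so $T'$ has bias at least $p^{-a-\varphi s_1}$ over $\Z/p^{\varphi-1}$. Repeat this $\varphi$ times. The total number of products is at most $a(d\log a)^{d^{O(1)}}\lesssim a^2$.
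\end{proof}

We shall use the following consequence of Newton's interpolation formula.

\begin{fact}\label{interp}
If a polynomial over $O$ of total degree at most $m$ takes values in $p^\varphi O$, then $m!$ times each of its coefficients lies in $p^\varphi O$.
\end{fact}

\begin{lemma}\label{free}
Let $c,\varphi\le d^{O(1)}$, and let $\psi$ be a list of $s\ge1$ polynomials in $O[z]$ without constant terms. Let $H\in O[z,W]$ be homogeneous of weighted degree $e\le d$ and linear in $W$. Suppose that $H(z,\cdot)\equiv0\pmod{p^\varphi}$ whenever $\psi(z)\equiv0\pmod{p^c}$. Then $p^{3d}H$ is congruent modulo $p^\varphi$ to a sum of $\lesssim s^2$ products of two homogeneous polynomials of positive degree.
\end{lemma}

\begin{proof}
Put $z=p\sum_{i\le d}a_iz_i$, using ordinary scalar multiplication. Requiring $\psi(z)$ to vanish modulo $p^c$ as a polynomial in $a$ imposes $\lesssim s$ congruences of degree less than $c$ on $(z_1,\dots,z_d)$. By Lemma \ref{warning} they hold with probability at least $p^{-s'}$, where $s'\lesssim s$.

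Let $H_m$ be the part of $H$ of ordinary degree $m$ in $z$. Taking $z=0$ gives $H_0\equiv0$. For $m\ge1$, the coefficient of $a_1\cdots a_m$ in $H(z,W)$ is $p^mT_m(z_1,\dots,z_m,W)$, where $T_m$ is multilinear and $T_m(z,\dots,z,W)=m!H_m$. By Fact \ref{interp}, the form $d!\,p^mT_m$ has bias at least $p^{-s'}$ over $\Z/p^\varphi$. Apply Lemma \ref{prank}, set all the $z_i$ equal to $z$, and take components of weighted degree $e$.
\end{proof}

\section{Smooth points}\label{s:smooth}

Let $C_1\ge4$ be an absolute integer constant, fixed at the end of this section. The constants written $O(\cdot)$ in bounds on exponents below do not depend on it. For $-1\le\ell\le L$ put
\begin{gather*}
\theta=10d^3C_1^{L+1},\qquad\theta_\ell=C_1^{\ell+1}\theta,\qquad\varphi_\ell=2^\ell\theta_\ell,\\
c_\ell=10(L+1-\ell)\varphi_L,\qquad\kappa_\ell=(L+1-\ell)d^2,\qquad D_\ell=2^{(2d+3)(L-\ell)}.
\end{gather*}
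All of these except $D_\ell$ are at most $d^{O(1)}$. Also $\varphi_L\le\theta^2$, $\kappa_\ell<\theta$ and $2D_\ell\le D$.

A \emph{$\Phi$-inverse} of a matrix $M$ is a matrix $R$ with $MR=p^\Phi\,\mathrm{Id}$.

\begin{fact}[Hensel]\label{hensel}
Let $F$ be a polynomial map over a torsion-free $p$-adically complete ring. Suppose that $F'(U)$ has a $\Phi$-inverse $R$, and that $F(U)\equiv0\pmod{p^c}$ with $c>2\Phi$. Then there is a unique $w\equiv0\pmod{p^{c-2\Phi}}$ with $F(U+p^\Phi Rw)=0$. The Jacobian at the new point has a $\Phi$-inverse. A homomorphism to another such ring which kills $F(U)$ also kills $w$.
\end{fact}

This follows by iteration from $F(U+p^\Phi Rw)=F(U)+p^{2\Phi}(w+O(w^2))$.

\subsection{The statement}
A \emph{pair} $(P,M)$ consists of a type $P$ and a graded $P$-module $M$, generated in degree one, which has free components and contains $P_{>0}$ as a direct summand. Its rank is the largest rank of $M_j$ for $j\le d$. The \emph{trivial pair} consists of the trivial type and $M=P_{>0}$.

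Let $A$ be a robust model. Write $E^\ell$ and $E^{\le\ell}$ for its equations of level $\ell$ and of level at most $\ell$. They are polynomials in the variables $x=(z,Y)$. A \emph{vector} $W$ assigns an element of $M_j$ to each variable of weight $j$. At a $P$-point $x$, an equation $E$ of degree $j$ has a derivative $E'(x)W\in M_j$.

\begin{definition}\leavevmode
\begin{enumerate}
\item A \emph{configuration} $\bx=(x,W_1,W_2,\dots)$ is a $P$-point together with finitely many vectors. It is an \emph{$\ell$-solution} if $E^{\le\ell}(x)=0$ and $(E^{\le\ell})'(x)W_i=0$ for all $i$.
\item It is \emph{$\ell$-smooth} if, for each $0\le k\le\ell$, the map $W\mapsto(E^{\le k})'(x)W$ has a $\varphi_k$-inverse.
\item Let $\bx_0$ be an $\ell$-solution, and let $\psi$ be a list of polynomials over $O$ without constant terms. We denote by $\Sigma_\ell(\bx_0,\psi,\kappa)$ the set of $\ell$-solutions $\bx\equiv\bx_0\pmod{p^\kappa}$ such that
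\[
\psi\big((\bx-\bx_0)/p^\kappa\big)\equiv0\pmod{p^{c_\ell}}.
\]
\end{enumerate}
\end{definition}

\begin{theorem}[$\ell$]\label{smooth}
Let $A$ be robust and let $(P,M)$ have rank at most $D_\ell$. Let $\bx_0$ be an $\ell$-solution with at most $\rho_\ell$ vectors, and let $\psi$ have at most $\rho_\ell$ members. Then $\Sigma_\ell(\bx_0,\psi,\kappa_\ell)$ contains an $\ell$-smooth configuration.
\end{theorem}

The case $\ell=-1$ is trivial. We argue by induction on $\ell$, for all robust models at once.

\subsection{Solving equations on a cone}
Near an $\ell$-smooth point, Hensel's lemma gives a chart of radius $p^{-O(\varphi_\ell)}$. Using it would multiply the required precision by about $2^\ell$ at each level. The next lemma achieves the radius $p^{-O(\theta_\ell)}$, on a cone defined by cheap conditions.

For a model $B$ over $O[z]$, let $\Lambda(B)$ be the $p$-adic completion of $B[\tau]$. By \emph{setting $z=0$} we mean the map $\Lambda(B)\to O\langle\tau\rangle$ that kills $B_{>0}$. By \emph{scaling by $p^\sigma$} we mean applying to all the data the endomorphism of $\Lambda(B)$ that multiplies the part of total degree $m$ by $p^{\sigma m}$.

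\begin{lemma}\label{cone}
For $0\le k\le\ell$, let $F^k$ be a list of $\lesssim\rho_k^2$ polynomials in unknowns $U$ over $\Lambda(B)$. Suppose that, after setting $z=0$, we have $F(0)=0$ and each $(F^{\le k})'(0)$ has a $\varphi_k$-inverse. Then we can enlarge $B$ by steps of degree at most $2^{\ell-1}$ and total price at most $\rho_\ell^{-3}$, and scale by $p^\sigma$ with $\sigma\le20\theta_\ell$, so that the following hold.
\begin{enumerate}
\item The system has a solution $U$ at which its Jacobian has a $2\varphi_\ell$-inverse.
\item Any homomorphism to a torsion-free $p$-adically complete ring which kills $F(0)$ also kills $U$. In particular, $U$ vanishes at $z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $U$ has been found for $F^{<k}$, with a $2\varphi_{k-1}$-inverse $R$. By hypothesis there is a matrix $V$ over $O\langle\tau\rangle$ such that, at $z=0$, we have $(F^{<k})'V=0$ and $(F^k)'V=p^{\varphi_k}$. Put
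\[
V_1=p^{2\varphi_{k-1}}V-R\,(F^{<k})'(U)V.
\]
Then $(F^{<k})'(U)V_1=0$. The entries of $F^k(U)$ and of $(F^k)'(U)V_1-p^{\varphi_k+2\varphi_{k-1}}$ vanish at $z=0$, and there are $\lesssim\rho_k^4$ of them.

Put $n=4\varphi_k+1$, and write each entry as $\sum_{m\ge1,\,a\ge0}f_{m,a}\tau^a$ with $f_{m,a}\in B_m$. Adjoin $f_{m,a}/p^n$ for all $m\le2^{k-1}$ and $a<n$. The price is $\lesssim\rho_k^4/\rho_{k-1}$. Now scale by $p^{10\theta_k}$. Since $10\theta_k2^{k-1}\ge n$, all the other terms also become divisible by $p^n$.

Thus $(F^k)'(U)V_1$ is $p^{\varphi_k+2\varphi_{k-1}}$ times an invertible matrix. As $\varphi_k+4\varphi_{k-1}\le2\varphi_k$, the Jacobian of $F^{\le k}$ has a $2\varphi_k$-inverse. Fact \ref{hensel} completes the induction on $k$.
\end{proof}

\subsection{Cubes through the origin}
The next lemma converts a vanishing statement on the solution set into one on a cone with equations of lower level. Its conclusion (2) is an identity on the whole solution set.

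\begin{lemma}\label{transfer}
Let $-1\le\ell<L$, and assume Theorem \ref{smooth}$(\ell)$. Let $A$ be robust and let $(P,M)$ have rank at most $D_{\ell+1}$. Let $\bx_0$ be an $\ell$-solution with at most $s$ vectors, and let $\psi$ have at most $s$ members, where $1\le s\le\rho_\ell^{1/2}$. Let $H(x,W,\tau)$ be a polynomial over $O$, homogeneous of degree $e$ with $2^\ell<e\le d$, and linear in $W$. Suppose that, for some $\varphi\le\varphi_L$,
\[
H(x,W,1)\equiv0\pmod{p^\varphi}
\]
whenever $\bx\in\Sigma_\ell(\bx_0,\psi,\kappa_{\ell+1})$ and $(E^{\le\ell})'(x)W=0$.

Let $z$ now denote a new copy of the coordinates of $x$. Then there exist
\begin{itemize}
\item a $P$-point $u$ with $E^{\le\ell}(u)=0$,
\item a model $B$ over $O[z]$ generated in degrees at most $2^{\ell-1}$, with $\cost B\le\rho_\ell^{-2}$,
\item a list $\psi^\sharp$ of $\lesssim s$ elements of $B_{>0}$,
\item an element $H^\sharp\in B[W,\tau]$, homogeneous of degree $e$ and linear in $W$,
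\end{itemize}
with the following properties.
\begin{enumerate}
\item At each $O$-point of $B$ where $\psi^\sharp\equiv0\pmod{p^{c_\ell}}$, all the coefficients of $H^\sharp$ vanish modulo $p^\varphi$.
\item For some $m=O(\theta_\ell e)$ we have $H^\sharp(x-\tau\cdot u,W,\tau)=p^mH(x,W,\tau)$ in $\Q_p[x,W,\tau]$ modulo $E^{\le\ell}(x)$ and $(E^{\le\ell})'(x)W$.
\end{enumerate}
Here $W$ may include further weighted coordinates that do not occur in the equations.
\end{lemma}

\begin{proof}
Write $E=E^{\le\ell}$ and $\Phi=2\varphi_\ell$. Let $\omega$ range over $\{0,1\}^{d+1}$, and put $\omega_I=\prod_{i\in I}\omega_i$.

\emph{Step 1: a smooth cube.} Let $P_j''$ be spanned by the functions $\tau^a\omega_I$ with $I\ne\emptyset$ and $a+|I|\le j$, and put $P_j'=O\tau^j\oplus P_j''$. Since $\omega_i^2=\omega_i$, the algebra $P'$ is a type and $P''$ is an ideal generated in degree one. The pair
\[
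\tilde P=P\circ P',\qquad\tilde M_j=M_j\otimes(P_j'\oplus P_j'')
\]
has rank at most $D_\ell$. By homogeneity, $(|\omega|+\tau)\cdot\bx_0$ is an $\ell$-solution for this pair, with vectors in the summand $M\otimes P'$. We always project the vectors of a configuration to that summand.

Let $\tilde\bx(\tau,\omega)$ be congruent to this solution modulo $p^{\kappa_\ell}$. For $\omega\ne0$ and $t=|\omega|+p^{\kappa_\ell}\tau$, consider
\begin{equation}\label{side}
\psi\Big(\big(t^{-1}\cdot\tilde\bx(p^{\kappa_\ell}\tau,\omega)-\bx_0\big)\big/p^{\kappa_{\ell+1}}\Big).
\end{equation}
We have $p^{d^2}t^{-j}\in O[[p\tau]]$ for $j\le d$, and $\kappa_\ell-\kappa_{\ell+1}=d^2$. So \eqref{side} is a power series in $p\tau$. Its coefficients are polynomials over $O$, without constant terms, in the coordinates of $(\tilde\bx-(|\omega|+\tau)\cdot\bx_0)/p^{\kappa_\ell}$. Apply Theorem \ref{smooth}$(\ell)$ to the first $c_\ell$ coefficients, for all $\omega\neq0$. We obtain an $\ell$-smooth $\ell$-solution $\tilde\bx$ for which \eqref{side} vanishes modulo $p^{c_\ell}$. Its point satisfies $\tilde x(\tau,0)=\tau\cdot u$ for some $P$-point $u$ with $E(u)=0$.

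Smoothness on the summand $M\otimes P''$ gives two kinds of $\varphi_k$-inverses over $O[\tau]$ for $(E^{\le k})'$. The targets $M_j\otimes\omega_I$ give an inverse for the map between the coefficients that are nonconstant in $\omega$. The targets $M_j\otimes\omega_i$, evaluated at a vertex with $\omega_i=1$, give an inverse at each vertex $\omega\ne0$. Both statements also hold with $P_{>0}$ in place of $M$.

\emph{Step 2: moving the vertex at the origin.} Starting from $B=O[z]$, apply Lemma \ref{cone} four times.
\begin{enumerate}
\item[(i)] Put $X_\omega=\tilde x(\tau,\omega)+z+U(\omega)$, where $U(0)=0$ and each coordinate of $U$ of weight $j$ has degree at most $j$ in $\omega$. Solve for the vanishing of the nonconstant coefficients of $E(X_\omega)$. Then $E(X_\omega)=E(X_0)$ for all $\omega$.
\item[(ii)] For each $\omega\ne0$, correct $X_\omega$ to a point $X_\omega^*$ with $E(X_\omega^*)=0$.
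\item[(iii)] Correct the vectors of $\tilde\bx(\tau,\omega)$ so that they lie in the kernel of $E'(X_\omega^*)$. If there are no vectors, use the zero vector. This gives $\ell$-solutions $\mathbf X^*_\omega$ over $\Lambda(B)$, and $\Phi$-inverses $R_\omega$ of $E'(X_\omega^*)$.
\item[(iv)] Apply the lemma to the linear map which sends an $M$-valued function $U(\omega)$ as in (i) to the nonconstant part of $E'(X_\omega)U(\omega)$. This gives a $\Phi$-inverse $R$ of that map.
\end{enumerate}
The resulting model $B$ has the stated degrees and cost. Scale further by $p^{\kappa_\ell}$, and then by $p$. Let $p^\sigma$ be the total scaling, so that $\sigma=O(\theta_\ell)$. Then
\[
X_0=p^\sigma\cdot(\tau\cdot u+z),\qquad\mathbf X_\omega^*\equiv t_\omega\cdot\bx_0\pmod{p^{\kappa_\ell}},\qquad t_\omega:=|\omega|+p^\sigma\tau.
\]
For a vector of indeterminates $W$, put $W^0=p^\sigma\cdot W$ and
\begin{align*}
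(W_\omega)_\omega&=p^\Phi W^0-R\big(\text{nonconstant part of }E'(X_\omega)W^0\big),\\
W_\omega^*&=p^\Phi W_\omega-R_\omega E'(X_\omega^*)W_\omega\qquad(\omega\ne0).
\end{align*}
Then $E'(X_\omega)W_\omega=p^\Phi E'(X_0)W^0$ and $E'(X_\omega^*)W_\omega^*=0$. Define
\[
H^*=p^{d^2}\sum_{\omega\ne0}(-1)^{|\omega|+1}H(X_\omega^*,W_\omega^*,t_\omega).
\]
Let $H^\sharp$ be $p^{2\theta e}$ times the part of $H^*$ of degree $e$ in $(z,W,\tau)$.

\emph{Step 3: proof of} (1). The elements $\psi\big((t_\omega^{-1}\cdot\mathbf X_\omega^*-\bx_0)/p^{\kappa_{\ell+1}}\big)$ lie in $\Lambda(B)$. By Step 1 they vanish modulo $p^{c_\ell}$ at $z=0$. Because of the last scaling, their terms of total degree at least $c_\ell$ also vanish modulo $p^{c_\ell}$. Let $\psi^\sharp$ consist of their coefficients $f_{m,a}\in B_m$ with $m\ge1$ and $m+a<c_\ell$.

Let $\zeta$ be a point of $B$ as in (1). At $\alpha\cdot\zeta$, for any $\alpha,\tau\in O$, the configuration $t_\omega^{-1}\cdot\mathbf X_\omega^*$ lies in $\Sigma_\ell(\bx_0,\psi,\kappa_{\ell+1})$. The vector $p^{d^2}(t_\omega^{-1}\cdot W_\omega^*)$ is integral and tangent there. By the hypothesis and homogeneity, $H^*$ vanishes modulo $p^\varphi$.

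So the coefficient in $H^*$ of each coordinate of $W$ is a restricted power series in $(\alpha,\tau)$ with values in $p^\varphi O$. Since $\varphi\le\theta^2$, substituting $(p^\theta\alpha,p^\theta\tau)$ turns it, modulo $p^\varphi$, into a polynomial of degree less than $\theta$. By Fact \ref{interp}, its coefficients of degree at most $e$ are killed modulo $p^\varphi$ by $p^{\theta e+\theta}$. This proves (1).

\emph{Step 4: proof of} (2). Substitute $z=x-\tau\cdot u$ in the graded ring of (2). We work in the $p$-adic completion of the subring generated by $x,W,\tau$ and the image of $B$. There $X_0=p^\sigma\cdot x$, so $E(X_\omega)=0$ and $E'(X_\omega)W_\omega=0$ for all $\omega$. Lemma \ref{cone}(2) gives $X_\omega^*=X_\omega$, and hence $W_\omega^*=p^\Phi W_\omega$. The function $H(X_\omega,W_\omega,t_\omega)$ has degree at most $e<d+1$ in $\omega$, so its alternating sum over the cube is zero. Therefore $H^*$ becomes $p^{d^2+2\Phi+\sigma e}H(x,W,\tau)$. The substitution preserves degrees, and (2) follows.
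\end{proof}

\begin{lemma}\label{null}
Let $-1\le\ell<L$, and assume Theorem \ref{smooth}$(k)$ for $k\le\ell$. Let $B$ be a model over $O[z]$ generated in degrees at most $2^\ell$, with $\cost B\le1$. Let $\psi$ be a list of at most $s$ elements of $B_{>0}$, where $1\le s\le\rho_\ell^{1/2}$. Let $H\in B[W]$ be linear in the weighted variables $W$ and homogeneous of degree $e$, a power of two with $2^\ell<e\le d$. Suppose that $\varphi\le\varphi_L$, and that $H\equiv0\pmod{p^\varphi}$ at each $O$-point of $B$ where $\psi\equiv0\pmod{p^{c_\ell}}$.

Then there is a model $B'\supset B[W]$ over $O[z,W]$, generated in degrees at most $e/2$, such that
\[
\cost B'\lesssim\cost B+\rho_\ell^{-2}+s^2w_{e/2},\qquad p^mH\in p^\varphi B'\quad\text{for some }m=O(\theta_\ell e).
\]
\end{lemma}

\begin{proof}
If $\ell=-1$, then $B=O[z]$. Apply Lemma \ref{free}, and adjoin the factor of smaller degree in each product, divided by $p^\varphi$.

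If $\ell\ge0$, let $A$ be a robust hull of $B$. All its equations have level at most $\ell$. Write $H$ and $\psi$ as polynomials in the generators of $A$. Apply Lemma \ref{transfer} to the trivial pair and $\bx_0=0$, with our $W$ as the further coordinates. In $H^\sharp$, set $\tau$ and the other coordinates of the vector equal to zero. By Lemma \ref{transfer}(1), the present lemma for $\ell-1$ applies to the result. Push forward the model it provides by substituting the generators of $A$ for the corresponding variables, and adjoin its image to $A[W]$. The conclusion follows from Lemma \ref{transfer}(2), \eqref{steps} and \eqref{hull}.

There are at most $L$ stages, so the implied factors remain $p^{d^{O(1)}}$. The exponents $m$ add up to $O(\theta_\ell e)$, because the $\theta_k$ form a geometric progression.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}
Let $\ell\ge0$, and assume the theorem for smaller levels. Put $e=2^\ell$ and $\varphi=\varphi_\ell/2$. Add to $\psi$ the polynomials $E^\ell(x)$ and $(E^\ell)'(x)W_i$, written in the coordinates $(\bx-\bx_0)/p^{\kappa_\ell}$. Call the new list $\psi_1$, and put $\Sigma=\Sigma_{\ell-1}(\bx_0,\psi_1,\kappa_\ell)$. This set contains $\bx_0$.

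Let $T$ be the free $O$-module in which $(E^\ell)'(x)W$ takes values. For $\bx\in\Sigma$ put
\[
N(\bx)=\{(E^\ell)'(x)W:\ (E^{<\ell})'(x)W=0\}+p^\varphi T.
\]
Choose $\bx_1\in\Sigma$ for which $N=N(\bx_1)$ is maximal under inclusion. Append to $\bx_1$ a set of $\lesssim\rho_\ell$ vectors in the kernel of $(E^{<\ell})'(x_1)$ whose images generate $N/p^\varphi T$. Call the result $\bx_2$.

Let $\psi_2$ consist of the members of $\psi_1$ and the images of the appended vectors under $(E^\ell)'(x)$, each minus its value at $\bx_2$. It has $\lesssim\rho_\ell^2$ members. Put $\Sigma'=\Sigma_{\ell-1}(\bx_2,\psi_2,\kappa_\ell)$. If $\bx\in\Sigma'$, then forgetting the appended vectors gives an element of $\Sigma$, and those vectors show that $N(\bx)\supset N$. By maximality,
\begin{equation}\label{frozen}
N(\bx)=N\qquad\text{for all }\bx\in\Sigma'.
\end{equation}

We claim that $N\supset p^{\varphi-1}T$. If not, there is a linear form $\lambda=(\lambda_j)$ on $T$, nonzero modulo $p$, with $\lambda(N)\subset p^\varphi O$. By \eqref{frozen}, the polynomial
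\[
H(x,W,\tau)=\sum_{e/2<j\le e}\tau^{e-j}\lambda_jE_j'(x)W
\]
satisfies the hypothesis of Lemma \ref{transfer} at level $\ell-1$. That lemma provides $u$, $B$, $\psi^\sharp$ and $H^\sharp$. In $H^\sharp$, regard each product of a power of $\tau$ with a coordinate of $W$ as a new variable of the same degree. Lemma \ref{null} at level $\ell-1$ then gives a model $B'$, generated in degrees at most $e/2$, with $p^{m'}H^\sharp\in p^\varphi B'$. Its cost is $\lesssim\rho_{\ell-1}^{-2}+\rho_\ell^4/\rho_{\ell-1}$, and hence at most $\rho_\ell^{-2}$.

The square-zero extension $P\oplus M$ is a type, and $E(x+W)=E(x)+E'(x)W$. Use the notation of Proposition \ref{gauss} for this type. Push forward the steps that produce $B'$ by substituting $z=x-\tau\cdot u$ and restoring the powers of $\tau$. These steps involve only variables of weight at most $e/2$, so they give an extension $A'$ of $A_{\rm low}[\tau]$. All the new generators vanish at $(x,W,\tau)=(u,0,1)$, which is therefore a point of $A'$. By Lemma \ref{transfer}(2),
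\[
H\in p^{\varphi-m-m'}A'[Y],\qquad m+m'=O(\theta_{\ell-1}e).
\]
Now $\varphi=C_1\theta_{\ell-1}e/2$. We fix $C_1$ so large that $\varphi-m-m'\ge\theta_{\ell-1}e\ge4d^2$. This contradicts Proposition \ref{gauss} and proves the claim.

By Theorem \ref{smooth}$(\ell-1)$, applied in the smaller ball $\bx\equiv\bx_2\pmod{p^{\kappa_{\ell-1}}}$, the set $\Sigma'$ contains an $(\ell-1)$-smooth configuration $\bx$. By the claim, \eqref{frozen} and Nakayama's lemma, $(E^\ell)'(x)$ maps the kernel of $(E^{<\ell})'(x)$ onto a module containing $p^{\varphi-1}T$. Since $\varphi+\varphi_{\ell-1}\le\varphi_\ell$, the configuration is $\ell$-smooth.

Forget the appended vectors. The equations defining an $\ell$-solution hold at $\bx$ modulo $p^{c_{\ell-1}}$. Their Jacobian has two diagonal blocks, one for the point and one for the vectors, and is block triangular. So it has a $2\varphi_\ell$-inverse. Fact \ref{hensel} gives an $\ell$-solution congruent to $\bx$ modulo $p^{c_{\ell-1}-2\varphi_\ell}$. As $c_{\ell-1}-2\varphi_\ell\ge c_\ell+\kappa_\ell$, this solution is still $\ell$-smooth and lies in $\Sigma_\ell(\bx_0,\psi,\kappa_\ell)$. \qed

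\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p_0=(2r)^{d^{O(1)}}$ be the value of $\rho_0^{100d}$ for $\varpi=2$. Take $\varpi=2$ if $p\ge p_0$, and $\varpi=p$ otherwise. Since $100^L\le d^7$, in both cases
\[
\rho_0^2=\big(r\varpi^{d^{C_0}}\big)^{2\cdot100^L}\le(2r)^{d^C}
\]
for an absolute constant $C$.

Fix $k\ge1$. The model $O[x][f_1/p^k,\dots,f_r/p^k]$ has at most $r$ generators, and $rw_d\le1$. So it has a robust hull $A$. By \eqref{hull}, the number $R_0$ of equations of $A$ is at most $\rho_0^2\le R$, whatever the value of $k$. By Proposition \ref{large} in the first case, and Theorem \ref{smooth}$(L)$ with $\bx_0=0$ in the second, these equations have a solution at which the Jacobian has a $\Phi$-inverse. Here $\Phi$ is $0$ or $\varphi_L$, and does not depend on $k$.

As $O$ is a local ring, some $R_0$ columns of the Jacobian generate its image. Choose $n-R$ coordinates of $x$ that do not correspond to these columns. If we change them by arbitrary multiples of $p^{2\Phi+1}$, Fact \ref{hensel} restores the equations by changing only the coordinates that correspond to the chosen columns. At every solution, each $f_i/p^k$ is integral. Hence the projection of
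\[
Z_k=\{x\in O^n:\ f_i(x)\in p^kO\text{ for all }i\}
\]
to those $n-R$ coordinates contains a residue class modulo $p^{2\Phi+1}$.

There are finitely many choices of the coordinates and of the class, so one choice occurs for infinitely many $k$. The sets $Z_k$ are compact and decreasing. Therefore the projection of $\bigcap_kZ_k$ contains that class.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
The first assertion combines Theorem \ref{main} with \eqref{lower}. For the second, restrict the variables to $\Q_p$ and expand each form in a basis of $K/\Q_p$. This gives $mr$ forms over $\Q_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{birch}]
Let $V^*$ be the locus where the Jacobian has rank less than $r$. Birch's theorem \cite{Bi} gives a nontrivial rational zero if $V^*$ has codimension greater than $r(r+1)(d-1)2^{d-1}$ and there are nonsingular zeros over $\mathbb R$ and over every $\Q_p$. We may assume that $C$ is large enough for the first condition to hold. By Theorem \ref{main}, the Zariski closure of the set of $p$-adic zeros has dimension greater than $\dim V^*$, so some $p$-adic zero is nonsingular. If $d$ is odd, choose a real subspace of dimension $r+1$ that meets $V^*$ only at the origin. It contains a nontrivial zero by the Borsuk--Ulam theorem, and this zero is nonsingular.
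\end{proof}

\end{document}
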